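\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}
\def\RR{{\mathbb R}}
\def\AA{{\mathbb A}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cJ{{\mathcal J}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cP{{\mathcal P}}
\def\cS{{\mathcal S}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\dv{\operatorname{div}}
\def\curl{\operatorname{curl}}
\def\grad{\operatorname{grad}}
\def\tr{\operatorname{tr}}
\def\Ric{\operatorname{Ric}}
\def\fin{\begin{flushright}{\it Q.E.D.}\end{flushright}}

\begin{document}

\title[Dynamics of Point Singularities]{Dynamics of Point Singularities in Einstein--Maxwell--Dilaton Gravity}
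\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve a local Cauchy problem for finitely many charged point particles in general relativity. As Einstein, Infeld and Hoffmann proposed, the particles are timelike curvature singularities and only the field equations are imposed. The theory is the four-dimensional Einstein--Maxwell--dilaton system with coupling $1<a^2<3$, and the singularities are of extremal type. Every solution of the constraints with such singularities has a development that extends beyond the Cauchy horizon and contains them as naked singularities. Among the developments that preserve their conical structure, it is locally unique up to isometry, and it depends continuously on the data. There is no assumption of symmetry or smallness. The proof rests on a gauge in which the linearized system is a positive wave operator in a higher, in general fractional, dimension.
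\end{abstract}

\maketitle

\section{Introduction}

The Einstein--Maxwell--dilaton system is a standard model in string theory and Kaluza--Klein theory. In dimension $1+3$ its Lagrangian is
$$
R(\mathbf g)-2|d\phi|^2-e^{-2a\phi}\,\mathbf F_{\mu\nu}\mathbf F^{\mu\nu},\qquad d\mathbf F=0 .
$$
For $a>1$ we put
$$
m:=\frac{2}{a^2-1},\quad M:=m+1,\quad g:=e^{2\phi/a}\mathbf g,\quad \rho=e^{\sigma}:=e^{-(a^2-1)\phi/a},\quad F:=2\mathbf F .
$$
With $(F\circ F)_{\mu\nu}:=F_{\mu\beta}F_\nu{}^\beta$, the field equations become $\cE:=(\cE^g,\cE^\sigma,\cE^A)=0$, where
\begin{equation}\label{eq}
\begin{split}
\cE^g&:=2\Ric(g)-2m(\operatorname{Hess}_g\sigma+d\sigma\otimes d\sigma)-\rho^2F\circ F,\\
\cE^\sigma&:=-\Box_g\sigma-m|d\sigma|_g^2+\tfrac1{4m}\rho^2F_{\mu\nu}F^{\mu\nu},\qquad
\cE^A:=-\rho^{-m-2}\dv_g(\rho^{m+2}F).
\end{split}
\end{equation}
The signature is $(-+++)$ and divergences are taken on the first index. Every positive harmonic function $U$ on an open subset of $\RR^3$ gives a static solution \cite{GM,GHS,Shi}:
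$$
\rho=U^{-1/M},\qquad g=-dt^2+\rho^{-2m}d\mathbf x^2,\qquad F=\sqrt{2m/M}\,*dU .
$$
The poles of $U$ are called extremal dilaton black holes, although they have no horizon. Up to the symmetry $(\rho,F)\mapsto(c\rho,\pm c^{-1}F)$, the solution is asymptotic at each pole to the exact solution
\begin{equation}\label{cone}
\hat g=-dt^2+dr^2+r^2g_S,\qquad \hat\rho=r,\qquad \hat F=\kappa\,\epsilon_S,\qquad \kappa:=\sqrt{2mM},
\end{equation}
where $(S,g_S)$ is the round sphere of radius $1/M$ and $\epsilon_S$ is its area form. We call (\ref{cone}) {\it the cone}. The scalar curvature of $\mathbf g$ blows up like $r^{-m-2}$, and the singularity $r=0$ is timelike. Two problems lead us to study the dynamics of these singularities.\\

{\it (i)} Einstein, Infeld and Hoffmann \cite{EIH} proposed that particles are point singularities whose motion is determined by the field equations alone. Burtscher, Kiessling and Tahvildar-Zadeh \cite{BKT} state what a rigorous version of this program requires: an at least locally well-posed joint evolution problem for the geometry, the electromagnetic field and the singularities. Point masses cannot be treated as distributional sources \cite{GT}. They make sense in perturbation theory (see \cite{MPU} for the second order), and small black holes can be glued along geodesics \cite{Hglue}, but neither approach gives such an evolution problem. Kiessling and Tahvildar-Zadeh \cite{KT} obtain well-posedness for Bopp--Land\'e--Thomas--Podolsky electrodynamics without gravity. They leave the gravitational problem open, and suggest that a coupling of Jordan--Brans--Dicke type may be needed. The value $a^2=3$ is special: the poles then lift to regular points of a five-dimensional vacuum space-time \cite{GP,So}, where the classical theory applies. We know of no such lift for $1<a^2<3$.\\

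{\it (ii)} A space-time with a timelike singularity is not globally hyperbolic, and the theorem of Choquet-Bruhat and Geroch \cite{CBG} says nothing about the future of the singularity. For linear test fields the evolution may still be well defined \cite{Wald,IH}. Holzhey and Wilczek \cite{HW} found that the linear perturbations of an extremal solution with $a>1$ meet an infinite potential barrier. Horowitz and Marolf \cite{HM} proved that the spatial part of the scalar wave operator is essentially self-adjoint exactly when $a^2\le3$, and they raised the questions of time-dependent backgrounds and of higher spin. Hintz \cite{Hintz} has since built a general linear theory for timelike curves of conic singularities. We ask whether the evolution is still determined for the full nonlinear system, in which the singularity responds to the waves.\\

We give a positive answer to both problems, locally in time, for $1<a^2<3$, that is, for $m>1$.

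The method is the following. The natural measure on the cone is $\hat\rho^{\,m}d\mathrm{vol}=r^{n-1}dr\,dS\,dt$, where
$$
n:=m+3>4 .
$$
We find a gauge in which the whole linearized system reads
\begin{equation}\label{model}
\partial_t^2+\AA,\qquad \AA:=-\partial_r^2-\frac{n-1}r\partial_r+\frac{\Lambda}{r^2},
\end{equation}
with $\Lambda$ a self-adjoint operator on $S$. A decomposition into squares shows that $\Lambda\geq0$, and that its kernel consists of the rescalings of $t$ and $r$. The singularity therefore behaves like the origin of a space of dimension $n$. We use energies of order larger than $n/2$, in weighted Sobolev spaces enlarged by the two modes of the kernel. For linear waves in the anti-de Sitter space, the passage to a higher dimension was combined with high order energies and finitely many added modes in \cite{Bach}. The sign condition on $\Lambda$ is analogous to the tangential stability used for the Ricci flow on conical spaces \cite{KV}.

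Two difficulties remain. The nonlinear terms produce perturbations that are neither symmetric nor bounded in the energy space, and we absorb them by a Morawetz estimate. The usual proof of geometric uniqueness would require a nonlinear change of coordinates at the singularity. We replace it by a homotopy of gauges, along which the change of coordinates is generated by a linear equation.\\

Our result concerns smooth solutions of the constraints on a three-manifold $\Sigma$. The data are the metric $\bar g$ and the second fundamental form $k$ for $g$, the function $\sigma$ and its normal derivative $\dot\sigma$, the magnetic two-form $\bar F$ and the electric field $\bar E$. Let $\nabla$ be the connection of $\hat g$. We write $f=O(r^p)$ if $f$ is smooth and $|(r\nabla)^jf|\le C_jr^p$ for all $j$, norms being taken for $\hat g+2dt^2$. A {\it particle} is an end $(0,R)_r\times S$ of $\Sigma$ in which, up to the symmetry above, we have for some $p>2$
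\begin{equation}\label{data}
\bar g-dr^2-r^2g_S,\quad \sigma-\log r,\quad r^2(\bar F-\hat F),\quad rk,\quad r\dot\sigma,\quad r^2\bar E\ =\ O(r^p).
\end{equation}
Theorem \ref{main} states that data with finitely many particles have a development containing a full cylinder $\{0\le t\le T,\ 0<r\le R'\}$ around each particle, and that this development is locally unique up to isometry. The theorem applies to explicit data with any number of particles, at arbitrary positions and with charges of either sign. Uniqueness holds among the solutions that remain conical, in a sense given in Section 4. No world line, equation of motion or boundary value is prescribed.

\section{The field equations near the cone}

From now on $m>1$. We use the orthonormal coframe $e^0=dt$, $e^1=dr$, $e^2$, $e^3$ of $\hat g$. The indices $i,j$ run over $1,2,3$ and the indices $b,c$ over $2,3$. Parallel transport in $t$ and $r$ identifies tensor bundles with bundles over $S$. We denote by $\nabla^S$ the connection induced on them by $r\nabla$.

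We describe the fields near the cone by a section $u=(h,s,\alpha)$ of $E:=S^2T^*\oplus\RR\oplus T^*$. With $N:=e^{-h_{00}/2}$ and $L:=e^s$ we set
\begin{equation}\label{param}
\begin{gathered}
g=-N^2dt^2+2NL\,h_{0i}\,dt\,e^i+(\exp h)_{ij}e^ie^j,\qquad \rho=Lr,\\
F=\hat F+dA,\qquad A=r^{-1}\big(NL^{-1}\alpha_0\,dt+\alpha_ie^i\big),
\end{gathered}
\end{equation}
where $\exp h$ is the exponential of the matrix $(h_{ij})$. Let $\cJ=\cJ(u)$ be the fibre differential of $u\mapsto(g,\sigma,A)$. The parallel sections $(dt^2,0,0)$ and $(2\sum e^ie^i,1,0)$ span a space $Z$. The parametrization is chosen so that the pull-back by a dilation $\Phi(t,r)=(N_0t,L_0r)$ acts by
\begin{equation}\label{dil}
u\mapsto u\circ\Phi+z,\qquad z\in Z,\quad N(z)=N_0,\quad L(z)=L_0 .
\end{equation}
The equations (\ref{eq}) are also invariant under the scaling $u\mapsto u(\ell t,\ell r)$, $\ell>0$.

An infinitesimal gauge transformation is a pair $(X,\lambda)$ of a vector field and a function. We regard it as the section $Y=(X,r\lambda)$ of $E':=T\oplus\RR$, and we put $Z':=\RR\,(\partial_t,0)$. We define
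\begin{align*}
\cG_uY&:=(\cL_Xg,\ X\sigma,\ i_XF+d\lambda),\\
\cB_u(\dot g,\dot\sigma,\dot A)&:=\Big(\big[\dv \dot g+m\,\dot g(\grad\sigma,\cdot)-d(\tfrac12\tr \dot g+m\dot\sigma)-2m\dot\sigma\,d\sigma-\rho^2F(\cdot,\dot A^\sharp)\big]^\sharp,\\
&\qquad\quad r\big[\dv\dot A+(m+2)\dot A(\grad\sigma)\big]\Big),
\end{align*}
where all the metric operations refer to $g$. The contracted Bianchi identity, together with $dF=0$ and $\dv\dv=0$ on two-forms, gives
\begin{equation}\label{bianchi}
\cB_u\cE(u)=0\quad\text{for every }u .
\end{equation}
Our gauge function is $\cW(u):=(W,r\varpi)$, where
\begin{align*}
W^\mu&:=g^{\beta\nu}(\Gamma^\mu_{\beta\nu}-\hat\Gamma^\mu_{\beta\nu})-m\,g^{\mu\nu}\partial_\nu\sigma+m\rho^{-2}(r\partial_r)^\mu-\rho^2g^{\mu\beta}g^{\nu\iota}\hat F_{\beta\iota}A_\nu,\\
\varpi&:=g^{\mu\nu}\big(\nabla_\mu A_\nu+(m+2)A_\mu\partial_\nu\log r\big).
\end{align*}
We have $\cW(0)=0$ and $\cW'(0)=\cB_0\cJ(0)$. Moreover $\cW$ commutes with the pull-back by dilations, because they preserve $\nabla$, $r\partial_r$, $dr/r$ and $\hat F$. Given a gauge source $H$ in the sense of \cite{Fr}, which is a section of $E'$, the reduced operator is
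\begin{equation}\label{red}
\cP_H(u):=r^2L^2\cJ^{-1}\big[\cE(u)-\cG_u(\cW(u)-H)\big].
\end{equation}
We give $E$ the fibre norm $|h|^2+4ms^2+2|\alpha|^2$, and $E'$ the fibre norm $|X|^2+|r\lambda|^2$.

\begin{Theorem}\label{spec}
The operators $r^{-2}\cP_0'(0)$ on $E$ and $-\cB_0\cG_0$ on $E'$ have the form (\ref{model}). In both cases $\Lambda$ is symmetric and nonnegative, and it differs from $(\nabla^S)^*\nabla^S$ by a first order operator on $S$. Its kernel is $Z$ in the first case and $Z'$ in the second.
\end{Theorem}

{\it Proof of Theorem \ref{spec}.}
By homogeneity we may compute at $r=1$. Let $\eta:=dr/r$ and $\cF:=r\hat F$, and let $\Pi$ be the projector onto $TS$. The curvature of the cone is carried by $TS$, where the sectional curvature is $M^2-1$. We have
$$
\nabla\eta=\Pi-dr^2,\qquad \cF\circ\cF=\kappa^2\Pi,\qquad B:=\Ric-m\nabla\eta=m\,dr^2+mM\,\Pi,
$$
$$
C:=\nabla\eta-\tfrac1{2m}\cF\circ\cF=-dr^2-m\Pi .
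$$
The only nonzero components of $T:=\nabla\cF+\eta\otimes\cF$ are $T_{b1c}=-T_{bc1}=-\kappa\epsilon_{bc}$.

To linearize (\ref{red}) we use $2\operatorname{Hess}\sigma=\cL_{\grad\sigma}g$, $\hat\rho\,\delta F=d\alpha-\eta\wedge\alpha$, $\cF(\partial_r,\cdot)=0$ and
$$
2\,\delta\!\Ric_{\mu\nu}=-\nabla^\beta\nabla_\beta h_{\mu\nu}-2R_{\mu\beta\nu\iota}h^{\beta\iota}+2\Ric_{(\mu}{}^\beta h_{\nu)\beta}+2\nabla_{(\mu}(\dv h-\tfrac12d\tr h)_{\nu)} .
$$
The gauge term cancels the terms that contain $\dv h$, $\tr h$, $\nabla^2s$, $\eta\otimes ds$, $\dv\alpha$ or $\cF_\mu{}^\beta\nabla_\nu\alpha_\beta$. What remains is $-\nabla^\mu\nabla_\mu u-m\nabla_ru+\cV u$, where
\begin{align*}
(\cV u)^h_{\mu\nu}&=-2R_{\mu\beta\nu\iota}h^{\beta\iota}+2B_{(\mu}{}^\beta h_{\nu)\beta}+\cF_{\mu\beta}\cF_{\nu\iota}h^{\beta\iota}+4msC_{\mu\nu}\\
&\qquad+\cF_\mu{}^\beta\nabla_\beta\alpha_\nu+\cF_\nu{}^\beta\nabla_\beta\alpha_\mu+2T_{(\mu\nu)\beta}\alpha^\beta,\\
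(\cV u)^s&=(4m+2)s+C^{\mu\nu}h_{\mu\nu}+\tfrac1m\cF^{\mu\nu}\nabla_\mu\alpha_\nu,\\
(\cV u)^\alpha_\nu&=(m+2)\alpha_\nu+(B-2\nabla\eta+\cF\circ\cF)_{\nu\mu}\alpha^\mu+\cF^{\mu\beta}\nabla_\mu h_{\beta\nu}+T_{\mu\beta\nu}h^{\mu\beta}-2\cF_{\mu\nu}\nabla^\mu s .
\end{align*}
All the derivatives in $\cV$ are tangent to $S$, so we obtain (\ref{model}). The operator $\Lambda$ splits into three blocks, which act on $h_{00}$, on $(h_{0i},\alpha_0)$ and on $(h_{ij},s,\alpha_i)$. An integration by parts shows that each block is symmetric. In the same way, with $y=r\lambda$,
$$
-\cB_0\cG_0Y=-\nabla^\mu\nabla_\mu Y-m\nabla_rY+\big(B^{\mu}{}_\nu X^\nu+\cF^{\mu\nu}\nabla_\nu y,\ (m+2)y+\cF^{\mu\nu}\nabla_\mu X_\nu\big).
$$
This is the sum of the first two blocks. It therefore suffices to study the three blocks. The first one is the Laplacian of $S$, whose kernel consists of the constants.

In the rest of the proof $\nabla$, $\dv$ and $\curl$ are the intrinsic operators of $S$, and the integrals are over $S$. For a function $f$ of mean zero, a one-form $q$ and a symmetric trace-free tensor $\psi$, we recall that
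\begin{equation}\label{poinc}
\int|df|^2\ge2M^2\int f^2,\qquad \int(\dv q)^2+(\curl q)^2\ge2M^2\int|q|^2,
\end{equation}
\begin{equation}\label{boch}
\int|\nabla q|^2+M^2|q|^2=\int(\dv q)^2+(\curl q)^2,\qquad \int|\nabla\psi|^2+2M^2|\psi|^2=2\int|\dv\psi|^2 .
\end{equation}

For the second block we write $(h_{01},h_{0b},\alpha_0)=(x,q_b,y)$. Half of its quadratic form is
$$
\int|dx-q|^2+|\nabla q+xg_S|^2+mx^2+mM|q|^2+|dy|^2+(m+2)y^2+2\kappa y\curl q .
$$
By (\ref{boch}) this equals
$$
\int|dx|^2+|dy|^2+(m+2)(x^2+y^2)+(\dv q)^2+(\curl q)^2-m|q|^2+4x\dv q+2\kappa y\curl q .
$$
Since $\dv q$ and $\curl q$ have mean zero, (\ref{poinc}) bounds it from below by
$$
\int(m+2)(x^2+y^2)+\Big(1-\frac{m+4}{2M^2}\Big)(\dv q)^2+\Big(\frac1M-\frac m{2M^2}\Big)(\curl q)^2 .
$$
Hence the second block is positive definite.

For the third block we write $h_{11}=x$, $h_{1b}=q_b$, $h_{bc}=\tau\delta_{bc}+\psi_{bc}$ with $\psi$ trace-free, $\alpha_1=y$ and $\alpha_b=\epsilon_{bc}\zeta_c$. Then
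\begin{align*}
|\nabla^Su|^2={}&|dx-2q|^2+2|\nabla q+(x-\tau)g_S-\psi|^2+2|d\tau+q|^2+|\nabla\psi|^2+4q\cdot\dv\psi+4|q|^2\\
&+4m|ds|^2+2|dy-\epsilon\zeta|^2+2|\nabla(\epsilon\zeta)+yg_S|^2,\\
\int\langle\cV u,u\rangle={}&\int2m(x-2s)^2+4m^2(\tau-2s)^2+2(M^2-1)(|q|^2+|\psi|^2)+4(m+2)y^2\\
&\quad+2m(3m+4)|\zeta|^2+4\kappa\big[y\curl q+\zeta\cdot(\dv\psi+2q-d(\tau-2s))\big].
\end{align*}
We add these expressions, integrate by parts and use (\ref{boch}). The result is
\begin{equation}\label{squares}
\begin{split}
\int\langle\Lambda u,u\rangle=\int\ &2|\dv\psi+2q+\kappa\zeta|^2+2\big(\dv q+2(x-\tau)\big)^2+2\big(\dv\zeta+\kappa(\tau-2s)\big)^2\\
&+2(\curl q+\kappa y)^2+2(\curl\zeta+2y)^2+\big[2|dy|^2-4M(m-1)y^2\big]\\
&+\big[|dx|^2+2|d\tau|^2+4m|ds|^2-\Theta\big],
\end{split}
\end{equation}
where $\Theta:=4(x-\tau)^2+4m(\tau-2s)^2-2m(x-2s)^2$.

The mean values of $x,\tau,s,y$ decouple from the other variables. For them the integrand is
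$$
4(x-\tau)^2+2m(x-2s)^2+4m^2(\tau-2s)^2+(4m+12)y^2,
$$
which vanishes exactly on $Z$. Suppose next that $x,\tau,s,y$ have mean zero. By (\ref{poinc}) the first bracket in (\ref{squares}) contributes at least $8M\int y^2$. With $\bar x:=(x+2ms)/M$ we have, since $M>2$,
$$
\Theta=4M(\bar x-\tau)^2-\frac{2m(M-2)}M(x-2s)^2\le(2M+4)(M\bar x^2+2\tau^2)\le(2M+4)(x^2+2\tau^2+4ms^2).
$$
So the second bracket contributes at least $2(M-2)(M+1)\int (x^2+2\tau^2+4ms^2)$, and the form is nonnegative. If it vanishes, then $x=\tau=s=y=0$. The squares in (\ref{squares}) then give $q=\zeta=0$ and $\dv\psi=0$, and $\psi=0$ follows from (\ref{boch}).
\fin

We turn to the nonlinear structure. For a section $v$ of $E$ or $E'$, let $v^\perp$ be its pointwise projection orthogonal to $Z$ or $Z'$. We put
$$
Dv:=(r\nabla v,\ v^\perp),\qquad \gamma(u):=\hat g^{-1}-L^2g^{-1},
$$
$$
P_uv:=r^2\big(\partial_t^2v+\AA v+r^{-m}\nabla_\mu(r^m\gamma^{\mu\nu}(u)\nabla_\nu v)\big).
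$$
Here $\nabla v$ includes the time derivative. The symbol $G(u)$ stands for any multilinear map that depends smoothly on $u$ and on the point of $S$, and not on $(t,r)$. It may change at each occurrence. We shall also need the gauge variation written with a Lie derivative,
$$
\cK_uY:=\cJ^{-1}(\cL_Xg,\ X\sigma,\ \cL_XA+i_X\hat F+d\lambda)=\cJ^{-1}\cG_u\cS Y,\qquad \cS Y:=(X,\ r\lambda+rA(X)).
$$

\begin{Lemma}\label{struct}
For small $u$, the quantities $r\nabla\gamma(u)$, $\gamma(u)(dr,\cdot)$ and $r\cW(u)$ have the form $G(u)Du$. We have $\cP_H(u)=P_uu-\cN_H(u)$ with
\begin{equation}\label{nl}
\cN_H(u)=G(u)(Du,Du)+G(u)(Du,rH)+G(u)\,rH+G(u)\,r\nabla(rH).
\end{equation}
Furthermore $\cK_uY=\nabla_Xu+r^{-1}G(u)DY$, and
\begin{equation}\label{prop}
-r^2L^2\cB_u\cG_uY=P_uY+G(u)(Du,r\nabla Y)+\big[G(u)Du+G(u)(Du,Du)+G(u)r^2\nabla^2u\big]Y,
\end{equation}
\begin{equation}\label{gauge}
-r^2L^2\cS^{-1}\cW'(u)\cK_uY=P_uY+G(u)(Du,DY)-r^2L^2\cS^{-1}\nabla_X\cW(u).
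\end{equation}
\end{Lemma}

{\it Proof of Lemma \ref{struct}.}
For $z\in Z$ we have $\gamma(z)=(L^2N^{-2}-1)\partial_t\otimes\partial_t$, and $\cW(z)=0$ by (\ref{dil}). Taylor's formula in $u^\perp$ gives the first assertion.

The gauge term in (\ref{red}) removes all the second derivatives except $-g^{\mu\nu}\nabla_\mu\nabla_\nu(g,\sigma,A)$. By scaling,
$$
\cP_0(u)=-r^2L^2g^{\mu\nu}\nabla_\mu\nabla_\nu u+G_0(u)+G_1(u)r\nabla u+G(u)(r\nabla u,r\nabla u).
$$
By (\ref{dil}) we have $\cP_0(z)=0$ and $\cP_0'(z)=r^2(L^2N^{-2}\partial_t^2+\AA)$. Hence $G_0(z)=0$, $G_0'(z)=G_0'(0)$ and $G_1(z)=G_1(0)$. Taylor's formula gives (\ref{nl}) for $H=0$, and the other terms come from $\cG_uH$.

The operator in (\ref{prop}) has the same principal part. Its first order coefficients are affine in $r\nabla u$. Its zeroth order coefficient is a polynomial of degree two in $r\nabla u$ plus a term $G(u)r^2\nabla^2u$. A dilation multiplies $X^0$ by one constant and $(X^i,r\lambda)$ by another, and this commutes with the block decomposition of $\Lambda$. So at $u=z$ the operator is $r^2(L^2N^{-2}\partial_t^2+\AA)$, and (\ref{prop}) follows as before.

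The formula for $\cK_u$ is obtained by writing the Lie derivatives with $\nabla$. No background object depends on $t$, and neither $\hat F$ nor the curvature has a time component. Therefore the undifferentiated component $X^0$ enters $\cW'(u)\cK_uY$ only through $\nabla_X\cW(u)$, and
$$
\cW'(u)\cK_uY=\nabla_X\cW(u)+\cS\,g^{\mu\nu}\nabla_\mu\nabla_\nu Y+r^{-2}\big(G(u)DY+G(u)(Du,DY)\big).
$$
At $u=z$ we have $\cS=I$, and this operator equals $\cB_z\cG_z$. Taylor's formula gives (\ref{gauge}).
\fin

\section{Quasilinear wave equations on the cone}

We fix $p>2$ and put $J_0:=\lfloor n/2\rfloor+2\ge4$. The integer $J$ is either $J_0$ or $J_0-1$, so that $J\ge3$ and $0<J-n/2\le2$. We choose
$$
0<\delta<\min\Big(p-2,\ J_0-1-\frac n2,\ \frac1{3J_0}\Big),\qquad \varsigma:=\frac{1-\delta}2,
$$
in such a way that $\delta(\delta+n-2)$ is smaller than the positive eigenvalues of both operators $\Lambda$.

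Time runs over $[0,1]$. Unknowns and sources are supported in $\{r\le11+2t\}$. We fix a wedge
$$
\cU=\cU_\xi:=\{0\le t\le\xi r\},\qquad 0<\xi\le\tfrac14,
$$
and we call a section {\it retarded} if it vanishes on $\cU$. The constants of this section depend only on $m$ and $\delta$.

Let $L^2$ refer to the measure $r^{n-1}dr\,dS$. Let $H^k_b$ be the usual Sobolev space of the cylinder $\RR_{\log r}\times S$, and $\|v\|_{k,\omega}:=\|r^{-\omega}v\|_{H^k_b}$. Thus $L^2=r^{-n/2}H^0_b$. With $\partial v:=(\nabla v,v/r)$ we define
$$
\|v\|_{\cX}:=\|\partial v\|_{L^\infty_tL^2}+\|r^{-\varsigma}\partial v\|_{L^2_tL^2},\qquad \|f\|_{\cY}:=\|r^{\varsigma-2}f\|_{L^2_tL^2}.
$$
We say that $v$ has {\it finite energy} if $\partial v\in L^\infty_tL^2$. An operator
$$
Pv=r^2\big(\partial_t^2+\AA+\gamma^{\mu\nu}\nabla_\mu\nabla_\nu\big)v+b\,r\nabla v+cv
$$
on $E$ or $E'$ is {\it admissible} if $\gamma$ is a symmetric tensor, $b$ and $c$ are bundle maps, all three are supported in $r\le13$, and
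\begin{equation}\label{adm}
|\gamma|+r^{-\delta}\big(|r\nabla\gamma|+|\gamma(dr,\cdot)|+|b|\big)\le\varepsilon,\qquad \|c(t)\|_{1,\delta}\le\varepsilon .
\end{equation}
Here $\varepsilon$ is a small constant, fixed by the next proposition. The propagation speed of $P$ is then less than $2$.

\begin{Proposition}\label{energy}
Let $P$ be admissible. For every retarded $f\in\cY$, the equation $Pv=f$ has a unique retarded solution of finite energy, and
\begin{equation}\label{est}
\|v\|_\cX\le C\|f\|_\cY .
\end{equation}
If $v$ is retarded, has finite energy and satisfies $Pv=0$ for $r<R$, where $R\ge5$, then $v=0$ for $r<R-2$.
\end{Proposition}

{\it Proof of Proposition \ref{energy}.}
Let $v$ be a retarded solution of finite energy. We first use a Morawetz multiplier of the type employed for quasilinear equations in \cite{MS,HWY}. For $\tau>0$ let $\varphi:=r(r+\tau)^{\delta-1}$. Then $\delta\varphi/r\le\varphi'\le\varphi/r$ and $-(\varphi/r^2)'\ge\varphi/r^3$. We multiply $r^{-2}Pv$ by $\varphi\,(\partial_rv+\frac{n-1}{2r}v)$ and integrate. In terms of $\psi:=r^{(n-1)/2}v$ and $\Lambda_n:=\Lambda+\frac14(n-1)(n-3)$, the operator $\partial_t^2+\AA$ contributes
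$$
\frac d{dt}\int\varphi\langle\psi_t,\psi_r\rangle\,dr\,dS+\frac12\int\Big(\varphi'\big(|\psi_t|^2+|\psi_r|^2\big)-\Big(\frac\varphi{r^2}\Big)'\langle\Lambda_n\psi,\psi\rangle\Big)dr\,dS .
$$
By Theorem \ref{spec} and G\aa rding's inequality, $\Lambda_n$ is coercive on $H^1(S)$. So the last integral is at least $C^{-1}\|(\varphi/r)^{1/2}\partial v\|^2_{L^2}$.

After an integration by parts, the term with $\gamma$ gives the time derivative of a quantity bounded by $C\|\partial v\|^2_{L^2}$, and an error bounded by $C\varepsilon\|(\varphi/r)^{1/2}\partial v\|_{L^2}^2$. The terms with $b$ and $c$ give errors of the same size. For $c$ we use $H^1\cdot H^1\subset L^2$ on each dyadic shell.

If the multiplier is cut off near $r=0$, Friedrichs' lemma justifies this computation. The cutoff can be removed because $\varphi/r$ is bounded and $v$ has finite energy. We absorb the errors and let $\tau\to0$ to get
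\begin{equation}\label{mor}
\|r^{-\varsigma}\partial v\|_{L^2_tL^2}\le C\big(\|\partial v\|_{L^\infty_tL^2}+\|f\|_\cY\big).
\end{equation}

Next we write the equation in divergence form:
\begin{equation}\label{div}
r^2\big(\partial_t^2v+\AA v+r^{-m}\nabla_\mu(r^m\gamma^{\mu\nu}\nabla_\nu v)\big)=f_0 .
\end{equation}
Since $\delta-1=-2\varsigma$, (\ref{adm}) gives $\|f_0-f\|_\cY\le C\varepsilon\|r^{-\varsigma}\partial v\|_{L^2_tL^2}$. By the inequalities of Hardy and G\aa rding, the energy
$$
\frac12\int\Big((1+\gamma^{00})|v_t|^2+|v_r|^2+r^{-2}\langle\Lambda v,v\rangle-\gamma^{ij}\langle\nabla_iv,\nabla_jv\rangle\Big)r^{n-1}dr\,dS
$$
is equivalent to $\|\partial v\|^2_{L^2}$. Its time derivative is the integral of $r^{-2}\langle f_0,v_t\rangle$ plus a term bounded by $C|\partial_t\gamma||\partial v|^2$.

To justify this identity we regularize in $t$ only, as in \cite[Chapter 3, \S8]{LM}. The regularized $v_t$ is an allowed test function, because sections supported in $r>0$ are dense for the norm $\|\partial\cdot\|_{L^2}$. The commutators of the mollifier with $\gamma$ tend to zero by Friedrichs' lemma in $t$ and dominated convergence in space. Indeed $|\partial_t\gamma|\le\varepsilon r^{-2\varsigma}$, and the left side of (\ref{mor}) is finite. We obtain
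$$
\|\partial v\|^2_{L^\infty_tL^2}\le C\|f\|_\cY\|r^{-\varsigma}\partial v\|_{L^2_tL^2}+C\varepsilon\|r^{-\varsigma}\partial v\|^2_{L^2_tL^2}.
$$
Together with (\ref{mor}) this proves (\ref{est}) and uniqueness.

For existence we begin with (\ref{div}). Mollifying $\gamma$ in $t$ preserves (\ref{adm}) and makes $\partial_t\gamma$ bounded. For $r^{-2}f_0\in L^2_tL^2$, the Galerkin method then gives a solution of finite energy with zero Cauchy data. It is retarded and has the required support, by the classical domain of dependence property in $r>0$. Estimate (\ref{est}) and weak limits remove both restrictions on $\gamma$ and $f_0$. A Neumann series then handles the lower order terms.

For the last assertion, the classical property gives $v=0$ for $2<r<R-2$. So $\mathbf 1_{r<R-2}\,v$ is a retarded solution of the homogeneous equation, and it vanishes.
\fin

We now define the spaces of high order. For $x\ge0$ let
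$$
\beta(x):=\min\Big(J-\frac n2-x,\ -\delta x\Big).
$$
This function is concave, its slopes are at least $-1$, and $\beta(0)=0$. Our choice of $\delta$ gives
\begin{equation}\label{beta}
\beta(x)+\beta(y)\ge\beta(x+y),\qquad \beta(x)\ge\delta-x\ \text{ for }x\ge\tfrac12,
\end{equation}
\begin{equation}\label{top}
\beta(J-1)=1-\frac n2,\qquad\beta(J-1-\varsigma)=1+\varsigma-\frac n2,\qquad \beta(J-1-\varsigma)+\delta=2-\varsigma-\frac n2\le-\delta J .
\end{equation}
The norms of {\it level} $i$ are
$$
|f|_{0,k}:=\sup_t\|f(t)\|_{k,\delta},\qquad |f|_{i,k}:=\sup_t\|f(t)\|_{k,\beta(i)}+\Big(\int_0^1\|f(t)\|^2_{k,\beta(i-\varsigma)}dt\Big)^{1/2}\quad(i\ge1),
$$
where the suprema are essential. We put
$$
[f]_J:=\sum_{i=0}^{J-1}|\partial_t^if|_{i,J-1-i},\qquad \|v\|_{\cX^J}:=[Dv]_J,\qquad
\|f\|_{\cY^J}:=\sum_{i=0}^{J-2}|\partial_t^if|_{i,J-2-i}+\|\partial_t^{J-1}f\|_\cY,
$$
$$
\langle f\rangle_J:=[f]_J+\|f\|_{\cY^J}+\|r\nabla f\|_{\cY^J}.
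$$
We record some consequences of these definitions. Sobolev's inequality gives $|Dv|\le Cr^\delta\|v\|_{\cX^J}$. Hence $v$ is bounded and
\begin{equation}\label{tip}
|v-z(t)|\le Cr^\delta\|v\|_{\cX^J}
\end{equation}
for a continuous function $z(t)$ with values in $Z$ or $Z'$. Bounded sets of $\cX^J$ are relatively compact in $C^1_{loc}(r>0)$. By (\ref{beta}), the bound on the slopes and Hardy's inequality,
\begin{equation}\label{hardy}
|rf|_{i,k}\le C|f|_{i+1,k}\quad(i\ge0),\qquad |v|_{i,k+1}\le C|Dv|_{i,k}\quad(i\ge1).
\end{equation}
Therefore $\|v\|_{\cX^J}$ controls $|\partial_t^iv|_{i,J-i}$ for $1\le i\le J-1$, and $|\partial_t^ir^2\nabla^2v|_{i,J-2-i}$ for $0\le i\le J-2$. By (\ref{top}), the last term of $\|v\|_{\cX^J}$ is equivalent to $\|\partial_t^{J-1}v\|_\cX$.

\begin{Lemma}\label{prod}
Let $u$ be small in $\cX^J$. Then
$$
[G(u)f]_J\le C[f]_J,\qquad \|G(u)(f,f')\|_{\cY^J}\le C[f]_J[f']_J,
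$$
$$
\|G(u)f\|_{\cY^J}\le C\|f\|_{\cY^J},\qquad \|v\otimes f\|_{\cY^J}\le C\|v\|_{\cX^J}\|f\|_{\cY^J}.
$$
The commutator $[\partial_t^i,G(u)]r^2\nabla^2v$ is bounded by $C\|u\|_{\cX^J}\|v\|_{\cX^J}$, in the norm $|\cdot|_{i,J-2-i}$ if $i\le J-2$ and in $\cY$ if $i=J-1$. Finally $\langle f\rangle_{J_0-1}\le C[f]_{J_0}$.
\end{Lemma}

{\it Proof of Lemma \ref{prod}.}
The undifferentiated factors $G(u)$ and $v$ are uniformly locally in $H^J$ on the cylinder, so they are multipliers of $H^k_b$ for $0\le k\le J$. This settles the terms of Leibniz' formula that have only one other factor.

In each remaining term of a time derivative of order $i$, there are at least two other factors, of levels $i_j$ with $\sum i_j=i$. The $j$-th factor is controlled in $|\cdot|_{i_j,J-1-d_j}$, where
\begin{itemize}
\item $d_j=i_j-1$ for a time derivative of $u$ or $v$,
\item $d_j=i_j$ for a factor measured by $[\,\cdot\,]_J$,
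\item $d_j=i_j+1$ for a factor that comes from $\cY^J$ or from $r^2\nabla^2v$.
\end{itemize}
The third kind occurs at most once, and only together with the first. So $\sum d_j\le i$. Since $J-1>3/2$, the product of the spaces $H_b^{J-1-d_j}$ is contained in $H_b^{J-1-i}$.

It remains to add the weights. For the norms in $L^2_t$ we take one factor of positive level in $L^2_t$ and the others in $L^\infty_t$. A factor of level $0$ has weight $\delta>0$. So the subadditivity in (\ref{beta}) gives all the bounds in the norms $|\cdot|_{i,k}$.

For the bound in $\cY$, where $i=J-1$, we need by (\ref{top}) the weight $\beta(J-1-\varsigma)+\delta$. If some factor has level $0$, it supplies the extra $\delta$. Otherwise the weights are $\beta(x_j)$ with $x_j\ge\frac12$ and $\sum x_j=J-1-\varsigma$. If $\beta(x_j)=J-\frac n2-x_j$ for one $j$, we apply $\beta(x)\ge\delta-x$ to the other factors. If not, the total weight is $-\delta\sum x_j\ge-\delta J$, which suffices by (\ref{top}).

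For the last assertion we use (\ref{hardy}) and the fact that $\beta$ increases with $J$. For the term in $\cY$ we note that $[f]_{J_0}$ controls the time derivatives of order $J_0-2$ of $f$ and $r\nabla f$ with the weight $\min(2-\frac n2,-\delta(J_0-2))$. This weight is at least $2-\varsigma-\frac n2$.
\fin

\begin{Lemma}\label{ell}
Let $u$ be small in $\cX^J$, and at a fixed time let $\AA_u:=\AA+r^{-m}\nabla_i\,r^m\gamma^{ij}(u)\nabla_j$. Let $\omega\in[1-\frac n2,-\frac\delta2]\cup\{\delta\}$ and $0\le k\le J-2$. Every $v\in r^{1-n/2}H^1_b$ supported in $r\le13$ satisfies
$$
\|(r\partial_rv,\nabla^Sv,v^\perp)\|_{k+1,\omega}\le C\|r^2\AA_uv\|_{k,\omega}
$$
whenever the right side is finite.
\end{Lemma}

{\it Proof of Lemma \ref{ell}.}
We follow Kondrat'ev \cite{Ko}. The Mellin transform turns $r^2\AA$ into $\Lambda-\zeta(\zeta+n-2)$. Since $\Lambda\ge0$, the only pole of its inverse in the strip $2-n<\Re\zeta\le\delta$ is a simple pole at $0$, and the residue has range $\ker\Lambda$. Hence, for $2-n<\omega<0$, the map $r^2\AA:r^\omega H_b^{k+2}\to r^\omega H_b^k$ has a bounded inverse $I$, and these inverses agree for different weights. If $f\in r^\delta H^k_b$ is supported in $r\le13$, a shift of the contour gives $If=z+v'$ with $z\in\ker\Lambda$ and $\|v'\|_{k+2,\delta}\le C\|f\|_{k,\delta}$. As $Dz=0$, this proves the lemma for $u=0$.

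For general $u$ we consider $T:=r^2(\AA_u-\AA)I$ on sections supported in $r\le13$. It has norm at most $\frac12$ in $r^\omega H^k_b$, and also in the larger space $r^{1-n/2}H_b^{-1}$, which contains $r^2\AA v$. So $r^2\AA v=(1+T)^{-1}r^2\AA_uv$ belongs to $r^\omega H^k_b$, and the case $u=0$ applies.
\fin

\begin{Proposition}\label{high}
Let $u$ be small in $\cX^J$ and let $f\in\cY^J$ be retarded. The retarded solution of $P_uv=f$, on $E$ or on $E'$, satisfies $\|v\|_{\cX^J}\le C\|f\|_{\cY^J}$.
\end{Proposition}

{\it Proof of Proposition \ref{high}.}
The operator $P_u$ is admissible by Lemma \ref{struct}. We first assume that $v\in\cX^J$, and we put $v_i:=\partial_t^iv$ and $\mathcal R:=\|f\|_{\cY^J}+\|u\|_{\cX^J}\|v\|_{\cX^J}$. The equation reads
$$
r^2\big(\partial_t^2+\AA+\gamma^{\mu\nu}(u)\nabla_\mu\nabla_\nu\big)v=f+G(u)(Du,Dv).
$$
We differentiate it $J-1$ times in $t$. Proposition \ref{energy} and Lemma \ref{prod} give $\|v_{J-1}\|_\cX\le C\mathcal R$. For $i\le J-2$ we differentiate $i$ times and obtain
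$$
|r^2\AA v_i|_{i,J-2-i}\le|r^2v_{i+2}|_{i,J-2-i}+C\mathcal R .
$$
Lemma \ref{ell} and (\ref{hardy}) then give
$$
|Dv_i|_{i,J-1-i}\le C|Dv_{i+1}|_{i+1,J-2-i}+C\mathcal R .
$$
By descending induction $\|v\|_{\cX^J}\le C\mathcal R$. This is the desired estimate, since $u$ is small. It holds with the same constant on shorter time intervals.

To remove the assumption we mollify $u$ and $f$ in $t$. We average $u$ over later times, which slightly shortens the interval, and $f$ over earlier times, so that it stays retarded. The norms do not increase, and all the time derivatives of $Du$ and $f$ now satisfy bounds of level $0$. In particular $r^{-2}\partial_t^jf\in L^\infty_tL^2$, because $n>4$. Differentiating the Galerkin equations in $t$ shows that every $v_j$ has finite energy.

In the equation differentiated $j$ times we solve for $r^2\AA_uv_j$. Apart from $\partial_t^jf$, there are two kinds of terms. Those of the first kind are $r$ times an operator of order at most one in $(r\partial_r,\nabla^S)$, applied to some $v_{j'}$. Those of the second kind are operators of order two without zeroth order term, applied to some $v_{j'}$ with $j'<j$.

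Suppose that all the $v_j$ lie in $L^\infty_t(r^\omega H^k_b)$. Lemma \ref{ell} and induction on $j$ show that they lie in the same space with $\omega$ replaced by $\min(\omega+1,-\frac12)$ and $k$ by $\min(k+1,J)$. Starting from $(\omega,k)=(1-\frac n2,1)$ we reach $(-\frac12,J)$. One more step, with the weight $\delta$, gives $|Dv_j|_{0,J-1}<\infty$ for all $j$. So $v\in\cX^J$ and the estimate applies. We conclude by a weak limit and the uniqueness in Proposition \ref{energy}.
\fin

These linear results are enough to solve the reduced equations.

\begin{Theorem}\label{reduced}
There exist $\varepsilon_0,\varepsilon_1>0$ with the following property. Assume that
$$
\langle Dw\rangle_J+\langle rH\rangle_J+\|e\|_{\cY^J}\le\varepsilon_0,\qquad \cP_H(w)=e\ \text{ on }\cU .
$$
Then there is a unique $u$ such that
$$
\|u\|_{\cX^J}\le\varepsilon_1,\qquad u=w\ \text{ on }\cU,\qquad \cP_H(u)=e .
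$$
For fixed $w$, the map $(H,e)\mapsto u$ is Lipschitz from the norms above to $\cX$. The linearization $\cP_H'(u)$ is admissible. If in addition $H=\cW(w)$ on $\cU$ and $e=0$ for $r<9$, then
\begin{equation}\label{full}
\cE(u)=0,\qquad \cW(u)=H\qquad\text{for }r<7 .
\end{equation}
\end{Theorem}

{\it Proof of Theorem \ref{reduced}.}
Let $\mathcal O$ be the set of $u$ such that $\|u\|_{\cX^J}\le\varepsilon_1$ and $u-w$ is retarded. By weak compactness it is complete for the distance of $\cX$. For $u\in\mathcal O$ we define $\tilde u=w+v$, where $v$ is the retarded solution of
$$
P_uv=\cN_H(u)+e-P_uw .
$$
The right side is retarded. By (\ref{nl}) and Lemma \ref{prod}, its norm in $\cY^J$ is at most $C(\varepsilon_0+\varepsilon_1^2)$. Proposition \ref{high} shows that $\tilde u\in\mathcal O$ if $\varepsilon_0\ll\varepsilon_1\ll1$.

For $u_1,u_2\in\mathcal O$ and $d:=u_1-u_2$, we have
$$
P_{u_1}(\tilde u_1-\tilde u_2)=\cN_H(u_1)-\cN_H(u_2)-(P_{u_1}-P_{u_2})\tilde u_2=b\,r\nabla d+c\,d .
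$$
Every term of $b$ contains one of the factors $Du_1$, $Du_2$, $D\tilde u_2$, $rH$. Every term of $c$ contains one of these, or $r^2\nabla^2\tilde u_2$, or $r\nabla(rH)$. The bounds of level $0$ therefore give $r^{-\delta}|b|+\|c(t)\|_{1,\delta}\le C\varepsilon_1$. By (\ref{est}), $\|\tilde u_1-\tilde u_2\|_\cX\le C\varepsilon_1\|d\|_\cX$, so there is a unique fixed point. The same computation proves the Lipschitz dependence and the admissibility of $\cP_H'(u)$.

For the last assertion let $Y:=\cW(u)-H$. It is retarded. It has finite energy because $r^2\partial Y\in L^\infty_t(r^\delta H^0_b)$ and $n>4$. For $r<9$ we have $\cE(u)=\cG_uY$, hence $\cB_u\cG_uY=0$ by (\ref{bianchi}). That identity extends by approximation to our fields, which are locally in $H^3\cap C^1$. By (\ref{prop}), the operator $-r^2L^2\cB_u\cG_u$ is admissible. Proposition \ref{energy} gives $Y=0$ for $r<7$.
\fin

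\section{Dynamics of the point singularities}

We consider smooth data on $\Sigma$ that solve the constraints and have finitely many particles (\ref{data}). The numbers $J_0$ and $\delta$ are those of Section 3. A {\it conical development} is a solution of (\ref{eq}) on a neighbourhood of $\{0\}\times\Sigma$ in $[0,\infty)\times\Sigma$ that is smooth near $\{0\}\times\Sigma$, induces the data, and has the following properties at each particle.
\begin{itemize}
\item Its domain contains a cylinder $\{0\le t\le T,\ 0<r\le R'\}$. On this cylinder it has the form (\ref{param}), and the norm $\|u\|_{\cX^{J_0}}$, computed on the cylinder, is finite.
\item We have $u=O(r^p)$ in the part of the cylinder that lies in some wedge $\cU_\xi$.
\end{itemize}
No gauge condition is imposed. The second property only concerns the globally hyperbolic region, where it says that the coordinates respect the decay (\ref{data}). By (\ref{tip}), $u$ tends as $r\to0$ to some $z(t)\in Z$, which is not prescribed. So the fields are asymptotic at each time to a dilate of the cone, and the singularity remains timelike. Since $|r\nabla u|\le Cr^\delta$, the scalar curvature $R(\mathbf g)=2|d\phi|^2_{\mathbf g}$ is comparable to $r^{-m-2}$.

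\begin{Theorem}\label{main}
Let $1<a^2<3$.
\begin{enumerate}
\item Every smooth solution of the constraints with finitely many particles has a conical development.
\item Any two conical developments of the same data are locally isometric. More precisely, there is a $C^1$ diffeomorphism that fixes $\{0\}\times\Sigma$ and preserves $(g,\rho,F)$, between two neighbourhoods of $\{0\}\times\Sigma$ that contain a cylinder around each particle.
\item If a sequence of data satisfies (\ref{data}) with uniform constants and converges in $C^\infty_{loc}(\Sigma)$, the developments constructed in (1) exist on common cylinders. They converge there in $C^1_{loc}$ to the development of the limit.
\end{enumerate}
\end{Theorem}

{\it Proof of Theorem \ref{main}.}
We use the classical local theory \cite{CB,CBG}. Smooth solutions of the constraints have smooth developments, which are unique up to isometry in domains of dependence. On compact sets, and in a fixed gauge, the distance between two nearby developments in $C^j$ is bounded by a constant times the distance between their data in some $C^{j'}$.\\

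{\it The solution in a wedge.}
We work near one particle. Since $\bar F-\hat F$ is closed, integration along the rays from $r=0$ gives a potential for it with $rA=O(r^p)$. We rescale the shell $\ell/4<r<4\ell$ to unit size. The data are then within $C_j\ell^p$ of those of the cone in every $C^j$. For small $\ell$ their development therefore contains $\{\ell\le r\le2\ell,\ t\le r/2\}$, in Gaussian coordinates for $g$ and in the temporal gauge $A_0=0$. By uniqueness these solutions agree on their overlaps. They define a solution $u^{cl}=O(r^p)$ for $t\le r/2$ and small $r$. After the scaling $u\mapsto u(\ell t,\ell r)$ it is defined for $r\le11$, and the constants in $O(r^p)$ are multiplied by $\ell^p$.

We shall use the following remark. If $f=O(r^p)$ is supported in $\{t\le r\le11\}$, then $\langle f\rangle_J$ is bounded by finitely many of the constants $C_j$. Indeed $\partial_t^if=O(r^{p-i})$, the integration in $t$ gains a factor $r^{1/2}$, and $p>J-\frac n2+\delta$.

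Let $\chi$ be a smooth function equal to $1$ on $(-\infty,10]$ and to $0$ on $[11,\infty)$. For $0<\xi\le\frac14$ we put
$$
w:=\chi(r)\,\chi\Big(\frac{10\,t}{\xi r}\Big)\,u^{cl}.
$$
By the remark, $\langle Dw\rangle_J\to0$ as $\ell\to0$.\\

{\it Existence and continuous dependence.}
We take $\xi=\frac14$, $J=J_0$, $H:=\cW(w)$ and $e:=(1-\chi(r+1))\cP_H(w)$. Since $\cP_H(w)=r^2L^2\cJ^{-1}\cE(w)$ vanishes on $\cU\cap\{r\le10\}$, we have $\cP_H(w)=e$ on $\cU$. Also $e=0$ for $r<9$. The remark applies to $rH$ and $e$, so the hypotheses of Theorem \ref{reduced} hold for small $\ell$. We obtain a solution of (\ref{eq}) on $\{t\le1,\ r<7\}$ that equals $u^{cl}$ on $\cU$. For $t\le\xi$ and $r\ge1$ it is thus the classical development in Gaussian coordinates. Gluing the two at each particle proves (1).

In the situation of (3), one value of $\ell$ serves for the whole sequence, and $w$, $H$, $e$ converge in $C^\infty_{loc}$. The solutions are bounded by $\varepsilon_1$ in $\cX^{J_0}$, so they are relatively compact in $C^1_{loc}$. Every limit point solves the reduced problem of the limit data. The uniqueness in Theorem \ref{reduced} proves (3).\\

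{\it Uniqueness: normalization in the wedge.}
Let $u$ describe a conical development near a particle. We rescale dyadic shells to unit size and solve the geodesic equation. This shows that, in a small wedge, the normal exponential map of $\Sigma$ is $\exp X$, where $\exp$ is the exponential map of $\hat g$, $X=O(r^{p+1})$, and $X=0$ at $t=0$.

We multiply $X$ by $\chi(10t/\xi r)$ with $\xi$ small. For small $r$ this gives a diffeomorphism $\Psi$, equal to the identity outside a wedge, and we pull back the fields by it. By the homotopy formula, $\Psi^*\hat F-\hat F$ has a potential that is $O(r^{p-1})$ and is supported in that wedge. A gauge transformation with $\lambda=O(r^p)$, cut off in the same way, then puts $A$ in the temporal gauge on $\cU_\xi$, with the initial value chosen above.

These operations change $u$ by a term $O(r^p)$ supported in a wedge, so its norm stays finite. By classical uniqueness we now have $u=u^{cl}$ on $\cU_\xi$.

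Let $u^0$ and $u^1$ be two conical developments normalized in this way, with the same $\xi$. The scaling by $\ell\le1$ multiplies the terms of the norm of $\cX^{J_0}$ by $\ell^\delta$, $\ell^{i+\beta(i)}$ or $\ell^{i-1/2+\beta(i-\varsigma)}$. By (\ref{beta}) these factors are at most $\ell^{\delta/2}$. We rescale and then multiply by $\chi(r)$. The terms containing $\chi'$ are controlled by $\partial_tu^j$ and by the data. So we may assume that $u^0$ and $u^1$ are as small as we wish in $\cX^{J_0}$, that they equal $w$ on $\cU$, and that they solve (\ref{eq}) for $r<10$.\\

{\it Uniqueness: a homotopy of gauges.}
From now on $J=J_0-1$. For $j=0,1$ and $0\le\theta\le1$ we put
$$
H_j:=\cW(u^j),\quad e_j:=\cP_{H_j}(u^j),\quad H_\theta:=(1-\theta)H_0+\theta H_1,\quad e_\theta:=(1-\theta)e_0+\theta e_1 .
$$
By Lemmas \ref{struct} and \ref{prod}, $\langle rH_\theta\rangle_J$ and $\|e_\theta\|_{\cY^J}$ are small. We have $e_\theta=0$ for $r<10$. On $\cU$ we have $H_\theta=\cW(w)$ and $e_\theta=\cP_{H_\theta}(w)$. Theorem \ref{reduced} gives solutions $u_\theta$ that satisfy (\ref{full}) with $H=H_\theta$, and by uniqueness $u_0=u^0$ and $u_1=u^1$. We now show that this path is tangent to the gauge orbits.

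For $u=u_\theta$ we look for a retarded $Y_\theta=(X_\theta,r\lambda_\theta)$ that solves
$$
P_uY+G(u)(Du,DY)-r^2L^2\cS^{-1}\nabla_XH_\theta=-r^2L^2\cS^{-1}(H_1-H_0),
$$
where $G$ is the map in (\ref{gauge}). The right side is retarded and small in $\cY^J$. By Lemma \ref{prod}, the second and third terms on the left define a small operator from $\cX^J$ to $\cY^J$. Proposition \ref{high} and a Neumann series give a unique solution, which is small in $\cX^J$. By compactness and uniqueness, $u_\theta$ and $Y_\theta$ are continuous in $\theta$ with values in $C^1_{loc}$.

Let $k_\theta:=\cK_{u_\theta}Y_\theta$. It is retarded. By Lemma \ref{struct} we have $r^2\partial k_\theta\in L^\infty_t(r^\delta H^0_b)$, so $k_\theta$ has finite energy. For $r<7$, (\ref{gauge}) and (\ref{full}) give $\cW'(u_\theta)k_\theta=H_1-H_0$. In the same region the covariance of (\ref{eq}) gives $\cE'(u_\theta)k_\theta=\cL_{X_\theta}\cE(u_\theta)=0$. This identity extends by approximation to fields and vector fields in $H^3_{loc}\cap C^1$. Consequently
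\begin{equation}\label{tangent}
\cP_{H_\theta}'(u_\theta)\,k_\theta=-r^2L^2\cJ^{-1}\cG_{u_\theta}(H_1-H_0)\qquad\text{for }r<7 .
\end{equation}

The difference quotients of $\theta\mapsto u_\theta$ are bounded in $\cX$ by Theorem \ref{reduced}. Let $\dot u$ be one of their weak limits at $\theta$. Passing to the limit in the difference of the reduced equations, we see that $\dot u$ also satisfies (\ref{tangent}). Since $\cP_{H_\theta}'(u_\theta)$ is admissible, Proposition \ref{energy} gives $\dot u=k_\theta$ for $r<5$. In this region $u_\theta$ is therefore $C^1$ in all its variables, $\theta$ included, and
\begin{equation}\label{orbit}
\partial_\theta(g_\theta,\sigma_\theta,A_\theta)=\big(\cL_{X_\theta}g_\theta,\ X_\theta\sigma_\theta,\ \cL_{X_\theta}A_\theta+i_{X_\theta}\hat F+d\lambda_\theta\big).
\end{equation}

Let $\Phi_\theta$ be the flow of the $C^1$ vector field $-X_\theta$. As long as it is defined, (\ref{orbit}) gives $\Phi_\theta^*g_\theta=g_0$ and $\rho_\theta\circ\Phi_\theta=\rho_0$. It also gives
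$$
\partial_\theta\Phi_\theta^*A_\theta=\Phi_\theta^*(i_{X_\theta}\hat F+d\lambda_\theta),\qquad \partial_\theta\Phi_\theta^*\hat F=-d\,\Phi_\theta^*i_{X_\theta}\hat F,
$$
and hence $\Phi_\theta^*F_\theta=F_0$.

It remains to see that the flow does not leave the region. Start from a point with $t\le\frac12$ and $r\le2$. The function $\rho_\theta$ is constant along the trajectory and $\rho_\theta/r$ is close to $1$. So $r$ changes by a factor close to $1$, and the trajectory reaches neither $r=0$ nor $r=5$. It stays in $t\le1$ because $X_\theta$ is uniformly small, and in $t\ge0$ because $X_\theta=0$ on $\cU$.

Thus $\Phi_1$ is defined on $\{t\le\frac12,\ r\le2\}$. Running the flow backwards shows that the image of every cylinder contains a cylinder; for a short cylinder we use that $X^0_\theta\to0$ uniformly as $t\to0$, which follows from (\ref{tip}). Finally $\Phi_1$ is the identity on $\cU$. So it matches the classical isometry, which identifies the Gaussian coordinates of the two developments. This proves (2).
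\fin

We close with examples and open questions. Let
$$
U=1+\sum_j\frac{c_j}{|\mathbf x-\mathbf x_j|},\qquad V=1+\sum_j\frac{d_j}{|\mathbf x-\mathbf y_j|},\qquad c_j,d_j>0,
$$
where the sums are finite and all the poles are distinct. The time-symmetric data
$$
\rho=(UV)^{-1/M},\qquad \bar g=\rho^{-2m}d\mathbf x^2,\qquad \bar F=\sqrt{2m/M}\,*(V\,dU-U\,dV),\qquad k=0,\quad\dot\sigma=0,\quad\bar E=0
$$
solve the constraints. They are the magnetic form of the data (3.21) of Cveti\v c, Gibbons and Pope \cite{CGP}. Near a pole, taken as origin, we have $UV=\mu|\mathbf x|^{-1}(1+O(|\mathbf x|))$ for some $\mu>0$. With $r:=M\mu(|\mathbf x|/\mu)^{1/M}$, condition (\ref{data}) holds with $p=M>2$. The poles of $U$ and of $V$ carry charges of opposite signs. Theorem \ref{main} thus evolves any finite system of monopoles and antimonopoles released from rest, however close they are. Since the proof is local at each particle, the duality $(\phi,\mathbf F)\mapsto(-\phi,e^{-2a\phi}*\mathbf F)$ shows that electric particles may be included as well.

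By part (2), the world lines cannot be chosen: two histories of the singularities that start from the same data and remain conical describe, for a positive time, the same space-time. In this sense the field equations alone determine the motion.

The theorem is local in time. We have not constructed a maximal development, nor derived approximate equations of motion for well separated particles. The hypothesis $a^2<3$ is used twice. It gives $n>4$, which is the threshold of Horowitz and Marolf, and it gives the sign of the last bracket in (\ref{squares}). The case $a^2>3$ remains open, as does that of non-extremal singularities, in particular those of the Einstein--Maxwell system without dilaton.

\begin{thebibliography}{99}

\bibitem{Bach} A. Bachelot, New dynamics in the anti-de Sitter universe $AdS^5$, {\it Comm. Math. Phys.} 320 (2013), 723--759.

\bibitem{BKT} A. Burtscher, M. K.-H. Kiessling, A. S. Tahvildar-Zadeh, Weak second Bianchi identity for static, spherically symmetric spacetimes with timelike singularities, arXiv:1901.00813.

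\bibitem{CB} Y. Choquet-Bruhat, {\it General Relativity and the Einstein Equations}, Oxford University Press, 2009.

\bibitem{CBG} Y. Choquet-Bruhat, R. Geroch, Global aspects of the Cauchy problem in general relativity, {\it Comm. Math. Phys.} 14 (1969), 329--335.

\bibitem{CGP} M. Cveti\v c, G. W. Gibbons, C. N. Pope, Super-geometrodynamics, arXiv:1411.1084.

\bibitem{EIH} A. Einstein, L. Infeld, B. Hoffmann, The gravitational equations and the problem of motion, {\it Ann. of Math.} 39 (1938), 65--100.

\bibitem{Fr} H. Friedrich, On the hyperbolicity of Einstein's and other gauge field equations, {\it Comm. Math. Phys.} 100 (1985), 525--543.

\bibitem{GHS} D. Garfinkle, G. T. Horowitz, A. Strominger, Charged black holes in string theory, {\it Phys. Rev. D} 43 (1991), 3140.

\bibitem{GT} R. Geroch, J. Traschen, Strings and other distributional sources in general relativity, {\it Phys. Rev. D} 36 (1987), 1017.

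\bibitem{GM} G. W. Gibbons, K. Maeda, Black holes and membranes in higher-dimensional theories with dilaton fields, {\it Nucl. Phys. B} 298 (1988), 741.

\bibitem{GP} D. J. Gross, M. J. Perry, Magnetic monopoles in Kaluza--Klein theories, {\it Nucl. Phys. B} 226 (1983), 29.

\bibitem{HWY} K. Hidano, C. Wang, K. Yokoyama, On almost global existence and local well posedness for some 3-D quasi-linear wave equations, {\it Adv. Differential Equations} 17 (2012), 267--306.

\bibitem{Hintz} P. Hintz, Local theory of wave equations with timelike curves of conic singularities, arXiv:2405.10669.

\bibitem{Hglue} P. Hintz, Gluing small black holes along timelike geodesics I--III, preprints, 2023--2024.

\bibitem{HW} C. F. E. Holzhey, F. Wilczek, Black holes as elementary particles, {\it Nucl. Phys. B} 380 (1992), 447.

\bibitem{HM} G. T. Horowitz, D. Marolf, Quantum probes of spacetime singularities, {\it Phys. Rev. D} 52 (1995), 5670.

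\bibitem{IH} A. Ishibashi, A. Hosoya, Who's afraid of naked singularities? Probing timelike singularities with finite energy waves, {\it Phys. Rev. D} 60 (1999), 104028.

\bibitem{KT} M. K.-H. Kiessling, A. S. Tahvildar-Zadeh, The Einstein--Infeld--Hoffmann legacy in mathematical relativity I: the classical motion of charged point particles, arXiv:1906.00308.

\bibitem{Ko} V. A. Kondrat'ev, Boundary value problems for elliptic equations in domains with conical or angular points, {\it Trudy Moskov. Mat. Obshch.} 16 (1967), 209--292.

\bibitem{KV} K. Kr\"oncke, B. Vertman, Stability of Ricci de Turck flow on singular spaces, {\it Calc. Var. Partial Differential Equations} 58 (2019).

\bibitem{LM} J.-L. Lions, E. Magenes, {\it Non-Homogeneous Boundary Value Problems and Applications I}, Springer, 1972.

\bibitem{MS} J. Metcalfe, C. D. Sogge, Long-time existence of quasilinear wave equations exterior to star-shaped obstacles via energy methods, {\it SIAM J. Math. Anal.} 38 (2006), 188--209.

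\bibitem{MPU} J. Musaeus, A. Pound, S. D. Upton, Point particles in general relativity: beyond linear perturbation theory, arXiv:2609.10521.

\bibitem{Shi} K. Shiraishi, Multicentered solution for maximally charged dilaton black holes in arbitrary dimensions, {\it J. Math. Phys.} 34 (1993), 1480.

\bibitem{So} R. D. Sorkin, Kaluza--Klein monopole, {\it Phys. Rev. Lett.} 51 (1983), 87.

\bibitem{Wald} R. M. Wald, Dynamics in nonglobally hyperbolic, static space-times, {\it J. Math. Phys.} 21 (1980), 2802.

\end{thebibliography}

\end{document}
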